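\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[shortlabels]{enumitem}
\usepackage[top=30truemm,bottom=30truemm,left=25truemm,right=25truemm]{geometry}

\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Uu}{\mathrm{U}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
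\newcommand{\tphi}{\tilde{\phi}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{The Prasad conjecture for parabolically induced representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $E/F$ be a quadratic extension of $p$-adic fields and let $H$ be any connected reductive group over $F$. We give an exact formula for the $H(F)$-multiplicity of every standard module of $H(E)$ in terms of elliptic tempered characters of Levi subgroups. Granting Arthur's description of $R$-groups, the formula accounts for the ramification of the base change map and reduces the Prasad conjecture to elliptic parameters.
\end{abstract}
\maketitle
\subsection*{Keywords} Galois pairs, the Prasad conjecture, standard modules, $R$-groups, intertwining periods
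\subsection*{MSC(2020)} 22E50$\cdot$11F70$\cdot$22E35
\tableofcontents

\section{Introduction}
Let $F$ be a nonarchimedean local field of characteristic $0$ and let $E$ be a quadratic field extension of $F$, with $\Gal(E/F)=\{1,\sigma\}$. Let $H$ be a connected reductive group over $F$ and set $G=H(E)$. Fix a unitary character $\omega$ of $H(F)$ which is trivial on the image of $H_{\rm sc}(F)$. The distinction problem for this Galois pair asks for the multiplicities
\[m_H(\pi)=\dim\Hom_{H(F)}(\pi,\omega)\]
of the smooth representations $\pi$ of $G$.

For quasi-split $H$, Prasad \cite{Pra15} defines a quadratic character $\chi_H$ and a quasi-split group $H^{op}$ with $H^{op}(E)=G$. He conjectures that a member $\pi$ of a generic $L$-packet, with enhanced parameter $(\phi,\lambda)$, satisfies
\begin{equation}\label{prasad}
\sum_{\alpha\in H^1(\Gal(E/F),G)}\dim\Hom_{H_\alpha(F)}(\pi,\chi_H)=\sum_{\tphi\in F(\phi)}m(\lambda,\tphi)\frac{\deg\Phi(\tphi)}{d_0(\tphi)}.
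\end{equation}
Here $F(\phi)$ is the fiber over $\phi$ of the base change map $\Phi$ from $H^{op}(F)$ to $G$, and $m(\lambda,\tphi)$ is the dimension of the invariants of the component group $S_{\tphi}$ in $\lambda$. The number $d_0(\tphi)$ is the index of the image of $S_{\tphi}$ in $S_\phi^{\Gal(E/F)}$.

For square-integrable $\pi$, Beuzart-Plessis \cite{BP18} expresses $m_H(\pi)$ as an integral of the character of $\pi$, for every $H$. (See \cite{BPW23} for applications to classical groups.) Outside the discrete series, where $\Phi$ ramifies, the multiplicities have been found group by group: $\GL_n$ in \cite{Mat11}, $\SL_n$ in \cite{AP03,AP18}, $\Uu_n$ in \cite{FLO12,BP20}, $\GSp_4$ in \cite{Lu18}, and $\Uu_2$, $\SO_4$, $\Sp_4$ in \cite{Lu19}. For general $H$, the geometric lemma gives an upper bound \cite{Off17} and intertwining periods give a criterion for nonvanishing \cite{MO22,MOY24}. The upper bound is not sharp, even for $\Uu_2$. This paper determines, for every $H$, which terms of the geometric lemma survive.

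Parabolic subgroups, Levi subgroups and split tori of $G$ are taken over $E$. For a Levi subgroup $L$, let $A_L$ be its split center and let $\fa_L=X^*(L)\otimes\mathbb{R}$. The group $G$ acts on
\[X=\{g\sigma(g)^{-1}:g\in G\}\cong G/H(F)\]
by $g\cdot x=gx\sigma(g)^{-1}$. For $x\in X$, set $\theta_x=\mathrm{Ad}(x)\circ\sigma$ and write $Q^x$ for the fixed points of $\theta_x$ in a subgroup $Q$. The group $G^x$ is conjugate to $H(F)$, and we transport $\omega$ to it. Let $X(L)$ be the finite set of $L$-orbits of those $x$ for which $\theta_x(L)=L$. Each of them defines an $F$-form $L_x$ of $L$ with $L_x(F)=L^x$.

Let $P=MU$ be a parabolic subgroup of $G$. Let $\tau$ be an irreducible essentially square-integrable representation of $M$ whose real exponent $\nu_0\in\fa_M$ lies in the closed chamber of $P$. We use the following objects from the theory of $R$-groups \cite{Sil78,Art93}.
\begin{itemize}
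\item $\Sigma_\tau$ is the set of reduced roots $\alpha$ of $A_M$ which are orthogonal to $\nu_0$ and whose Plancherel factor $\mu_\alpha$ vanishes at $\tau$. It is a root system, and $\rho_\tau\in\fa_M$ is half the sum of its positive roots.
\item The stabilizer of $\tau$ in $N_G(M)/M$ is $W_\tau=W^0_\tau\rtimes R_\tau$, where $W^0_\tau$ is the Weyl group of $\Sigma_\tau$ and $R_\tau$ fixes $\rho_\tau$.
\item A finite central extension $\tilde R_\tau$ of $R_\tau$ acts on the normalized induction $I_P(\tau)=\bigoplus_\kappa\kappa\otimes\pi_\kappa$. The $\kappa$ are distinct irreducible representations of $\tilde R_\tau$ and the $\pi_\kappa$ are standard modules.
\end{itemize}
Every standard module occurs among the $\pi_\kappa$. This includes all irreducible tempered representations, all irreducible generic ones and, conjecturally, all members of generic $L$-packets. For $r\in\tilde R_\tau$, set $\Theta^G_{\tau,r}=\sum_\kappa\tr\kappa(r)\,\pi_\kappa$. If $m_H$ is extended linearly, then the numbers $m_H(\Theta^G_{\tau,r})$ determine each $m_H(\pi_\kappa)$.

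\begin{thm}\label{main}
Let $H$ be any connected reductive group over $F$.
\begin{enumerate}[(i)]
\item There is an identity
\[\dim\Hom_{H(F)}(I_P(\tau),\omega)=\sum_{\substack{x\in X(M)\\ \theta_x\rho_\tau=-\rho_\tau}}\dim\Hom_{M_x(F)}(\tau,\omega).\]
\item Let $r\in\tilde R_\tau$ and let $L\supset M$ be the Levi subgroup with $\fa_L=\fa_M^r$, so that $\Theta^L_{\tau,r}$ is elliptic. Then
\[m_H(\Theta^G_{\tau,r})=\sum_{\substack{x\in X(L)\\ \theta_x\rho_\tau=-\rho_\tau}}m_{L_x}(\Theta^L_{\tau,r}).\]
\end{enumerate}
\end{thm}

No form of the Langlands correspondence enters this theorem. Each term on the right of (i) is given by the integral formula of \cite{BP18}.

To compare with the Galois side, we keep track of the action of the component groups on the fibers of $\Phi$. Let $Z_\phi$ be the centralizer of $\phi$ and $\fz_\phi$ its Lie algebra, and similarly for $\tphi$. Near $\tphi$, the map $\Phi$ is $\fz_{\tphi}/\!/Z_{\tphi}\to\fz_\phi/\!/Z_\phi$. Let $D_{\tphi}$ be the coordinate ring of the scheme-theoretic fiber over $0$ of
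\[\fz_{\tphi}/\!/Z^\circ_{\tphi}\longrightarrow\fz_\phi/\!/Z^\circ_\phi.\]
It is a finite-dimensional representation of $S_{\tphi}$. We read the conjecture as the identity
\begin{equation}\label{refined}
\sum_\alpha\dim\Hom_{H_\alpha(F)}(\pi(\phi,\lambda),\chi_H)=\sum_{\tphi\in F(\phi)}\dim\Hom_{S_{\tphi}}(\lambda,D_{\tphi}),
\end{equation}
where $\pi(\phi,\lambda)$ is the standard module attached to $(\phi,\lambda)$. The term of $\tphi$ equals $m(\lambda,\tphi)$ if $\phi$ is discrete and $\deg\Phi(\tphi)$ if $Z_\phi$ is connected, as Prasad predicts. In the other cases we use it in place of the weight in \eqref{prasad}, and we do not claim that the two always agree.

\begin{thm}\label{reduction}
Let $H$ be quasi-split. Suppose that the Langlands correspondence for $G$ and its Levi subgroups has Arthur's properties {\rm(A1)} and {\rm(A2)} of \S5. Consider the quasi-split $F$-forms of the Levi subgroups of $G$, with the quadratic characters described in \S5.
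\begin{enumerate}[(i)]
\item If the conjecture holds for their elliptic parameters, then \eqref{refined} holds for every standard module of $G$.
\item If it holds for their discrete parameters, then for every $\phi$ the identity \eqref{refined} holds after summing over $\lambda$ with weights $\dim\lambda$. It holds for each $\lambda$ when the $R$-group of $\phi$ is trivial.
\end{enumerate}
\end{thm}

For principal series, the summed identity needs no hypothesis.

\begin{coro}\label{ps}
Let $H$ be any quasi-split group, with Borel subgroup $B$ and maximal torus $T\subset B$. Let $\chi$ be a character of $T(E)$ with dominant exponent and with parameter $\phi$. Then
\[\sum_\alpha\dim\Hom_{H_\alpha(F)}(I_B(\chi),\chi_H)=\sum_\lambda\dim\lambda\sum_{\tphi\in F(\phi)}\dim\Hom_{S_{\tphi}}(\lambda,D_{\tphi}),\]
where $\lambda$ runs over the irreducible representations of $S_\phi$ trivial on $Z(\hat H)^{W_E}$. In particular, $I_B(\chi)$ satisfies \eqref{prasad} when $Z_\phi$ is connected.
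\end{coro}

Prasad introduced $\deg\Phi$ in order to count lifts with multiplicity, and Beuzart-Plessis \cite{BP20} settled the case of $\Uu_n$ by studying unitary periods in families. We also work in families. We show that the multiplicity does not jump along the line through $\tau$ in the direction $\rho_\tau$, and that at a general point of this line the geometric lemma is exact. The analytic input is the Paley--Wiener theorem of Delorme--Harinck--Sakellaridis \cite{DHS21}, which builds on \cite{SV17}. The use of formal completions at a tempered representation follows Opdam--Solleveld \cite{OS13}.

\begin{rem}
We do not prove the conjecture for elliptic parameters, which include the discrete ones. For these $Z_\phi^\circ$ is a torus, so that $D_{\tphi}=\C$ and the right hand side of \eqref{refined} is just $\sum m(\lambda,\tphi)$.
\end{rem}

The paper is organized as follows. In \S2 we apply the geometric lemma to the universal unramified twist of $\tau$. In \S3 we split the resulting filtration away from the walls of $\Sigma_\tau$ and prove a symmetry of $\Sigma_\tau$. Theorem \ref{main} is proved in \S4. The Galois side is treated in \S5.

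\section{The geometric lemma for standard modules}
We may assume that $\omega=1$. Indeed, a $z$-extension $\tilde H\to H$ is surjective on $F$-points and on $E$-points, and passing to it changes neither the sets $X(L)$ nor the terms in Theorem \ref{main}. Then $\omega$ comes from a character of $(\tilde H/\tilde H_{\rm der})(F)$, so it extends to a unitary character of $\tilde H(E)$. We twist $\tau$ by the inverse of this extension.

Write $\fa=\fa_M$. Fix a maximal split torus $A_0\subset M$, and an inner product on $X^*(A_0)\otimes\mathbb{R}\supset\fa$ invariant under the Weyl group and the Galois action. Let $\cA$ be the completed local ring of $\fa_\C$ at $0$, with maximal ideal $\fm$. The group $M$ acts on $\cA$, and so on any $\cA$-module, through the universal unramified character. Set
\[I_\cA=I_P(\tau\otimes\cA),\qquad N=(I_\cA)_{H(F)}.\]
The space $N/\fm N$ is dual to $\Hom_{H(F)}(I_P(\tau),\C)$. For an involution $w$ of $\fa$, let $\fp_w\subset\cA$ be the ideal of its $(-1)$-eigenspace $\fa^{-w}$, and set
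\[V_w=\bigoplus_{x\in X(M),\ \theta_x|_\fa=w}\tau_{M^x}.\]
These spaces of coinvariants have finite dimension by \cite{Del10}.

Let us recall the geometric lemma \cite{HW93,LR03,Off17}. The $H(F)$-orbits on $P\backslash G$ correspond to the $P$-orbits on $X$. They are finite in number, and each contains a point $x$ with $\theta_x(A_0)=A_0$. The orbit of $x$ contributes to $I_\cA$ the compact induction of $\delta_P^{1/2}\tau\otimes\cA$ from $P^x$ to $G^x$. Put $M'=M\cap\theta_xM$ and $P'=M\cap\theta_xP$. The unipotent radical of $P^x$ projects onto that of $P'$, and for a Galois pair $\delta_{P^x}=(\delta_P\delta_{P'})^{1/2}$ on $M'^x$. By Shapiro's lemma, the smooth homology of this contribution is
\begin{equation}\label{shapiro}
H_*(M'^x,\ r_{P'}(\tau)\otimes\cA),
\end{equation}
where $r_{P'}$ is the normalized Jacquet functor. The orbits containing a point with $\theta_xM=M$ are in bijection with $X(M)$, because the $\theta_x$-stable Levi subgroups of $P\cap\theta_xP$ are conjugate under $P^x$.

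The next lemma is the familiar argument with central exponents.

\begin{lem}\label{exponent}
The homology \eqref{shapiro} vanishes unless $\theta_xM=M$ and $\theta_x\nu_0=-\nu_0$. If $\theta_xM=M$ and $w=\theta_x|_\fa$, then it is killed by $\fp_w$ and equals $\tau_{M^x}\otimes\cA/\fp_w$ in degree $0$.
\end{lem}
\begin{proof}
The central subgroup $A_{M'}^x$ acts trivially on the homology. So the homology vanishes unless some exponent of $r_{P'}(\tau)$ is trivial on $A_{M'}^x$. By Casselman's criterion the real part of this exponent is $\nu_0+\beta$, where $\beta$ is a nonnegative combination of roots of $A_{M'}$ in $M\cap\theta_xU$, and $\beta\neq0$ if $M'\neq M$. Thus $\beta$ is orthogonal to $\fa$, while $\theta_x\beta$ is a nonnegative combination of roots in $U$. Pairing the equation $(1+\theta_x)(\nu_0+\beta)=0$ with $\nu_0$ gives
\[\tfrac12|\nu_0+\theta_x\nu_0|^2+\langle\nu_0,\theta_x\beta\rangle=0.\]
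Both terms are nonnegative. Hence $\theta_x\nu_0=-\nu_0$ and $\theta_x\beta=-\beta$. Pairing the last equation with a strictly dominant vector of $\fa$ gives $\beta=0$, so $M'=M$.

Now let $\theta_xM=M$. If the central character of $\tau$ is nontrivial on $A_M^x$, then both the homology and $\tau_{M^x}$ vanish. Otherwise the elements $a-1$, $a\in A_M^x$, act through generators of $\fp_w$. Since $M^x$ acts trivially on $\cA/\fp_w$, the second assertion follows.
\end{proof}

For a dominant $\xi\in\fa$, define a $P$-invariant function on $X$ by $h_\xi(x)=\langle\xi,\theta_x\xi\rangle$ for $x$ as above. It depends only on the relative position of $Q$ and $\theta_xQ$, where $Q\supset P$ is the parabolic subgroup defined by $\xi$. For dominant $\xi$ and $\xi'$, the function $v\mapsto\langle\xi,v\xi'\rangle$ on the Weyl group is nonincreasing in the Bruhat order. Therefore the sets $\{h_\xi\leq c\}$ are open and $Q$-stable.

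Take $\xi$ in general position in the chamber of $P$. Then $h_\xi(x)$ determines the quadratic form $\langle\,\cdot\,,\theta_x\,\cdot\,\rangle$ on $\fa$. This form is that of an orthogonal involution $w$ only when $\theta_x$ preserves $\fa$ and induces $w$. So the orbits belonging to one $w$ form an entire level set of $h_\xi$. They all have the same dimension, and each is open in that level set.

\begin{prop}\label{filtration}
The open sets $\{h_\xi\leq c\}$ define a finite filtration of $N$ whose graded pieces are the modules $V_w\otimes\cA/\fp_w$, in the order of increasing $\langle\xi,w\xi\rangle$.
\end{prop}
\begin{proof}
We add one level set at a time. By Lemma \ref{exponent}, it is enough to show that the connecting map from the first homology of the level set of $w$ to the preceding coinvariants is zero. Its image is killed by $\fp_w$. By induction, its target is filtered by free modules over the rings $\cA/\fp_{w'}$ for earlier $w'$. So a nonzero image forces $\fa^{-w'}\subset\fa^{-w}$ for some earlier $w'$. But this inclusion implies $\langle\xi,w'\xi\rangle\geq\langle\xi,w\xi\rangle$, a contradiction.
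\end{proof}

\begin{lem}\label{unitary}
It suffices to prove Theorem \ref{main} for $\nu_0=0$.
\end{lem}
\begin{proof}
Let $Q_0$ be the parabolic subgroup defined by $\nu_0$, with Levi subgroup $L_0\supset M$. The data $\Sigma_\tau$ and $\tilde R_\tau$ are the same for $G$ and for $L_0$. By Lemma \ref{exponent}, only the open set $\{h_{\nu_0}=-|\nu_0|^2\}$ contributes to the homology. Hence
\[I_P(\tau)_{H(F)}\cong\bigoplus_{x\in X(L_0),\ \theta_x\nu_0=-\nu_0}I^{L_0}_{P\cap L_0}(\tau)_{L_0^x},\]
compatibly with $\tilde R_\tau$. The unramified character of $L_0$ attached to $\nu_0$ is trivial on these groups $L_0^x$, so the unitary case applies to each summand. On the right hand sides in Theorem \ref{main}, the terms with $\theta_x\nu_0\neq-\nu_0$ vanish because of the central character.
\end{proof}

In \S3 and \S4 we assume that $\tau$ is unitary.

\section{Intertwining periods and the zeros of the Plancherel measure}
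Let $J_{P'|P}(\nu):I_P(\tau_\nu)\to I_{P'}(\tau_\nu)$ be the standard intertwining operator between two parabolic subgroups with Levi subgroup $M$. It is a normalized operator times a product of scalar factors, one for each reduced root $\alpha$ which is positive for $P$ and negative for $P'$. The normalized operators are transitive, compatible with induction in stages, and regular and invertible at $\nu=0$. The factor of $\alpha$ is a function of $\langle\alpha,\nu\rangle$. At $0$ it has a simple pole if $\alpha\in\Sigma_\tau$, and it is regular and nonzero otherwise. (See \cite[\S2]{Art93} and \cite[IV, V]{Wal03}.)

For $x=g\cdot1$ with $\theta_xM=M$ and $\theta_x|_\fa=w$, consider the intertwining period
\[\cP_x(f,\nu)=\int_{P^x\backslash G^x}[f_\nu(hg)]\,dh\ \in\tau_{M^x},\qquad\nu\in\fa_\C^{-w},\]
where $f_\nu\in I_P(\tau_\nu)$ is a flat section and the bracket denotes the class in $\tau_{M^x}$. By \cite{MO22} and \cite[\S5]{MOY24}, it converges absolutely when $\mathrm{Re}\langle\alpha,\nu\rangle$ is large for all $\alpha>0$ with $w\alpha<0$, and it continues meromorphically. Let $\cP_w$, with values in $V_w$, be the sum of the $\cP_x$ over the $x$ belonging to $w$. We write $\cP_w^P$ when $P$ varies.

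We need two results of \cite{DHS21}, which hold for every $p$-adic symmetric space.

\begin{thm}[Delorme--Harinck--Sakellaridis]\label{DHS}\leavevmode
\begin{enumerate}[(i)]
\item If $\theta_xP$ is the opposite parabolic subgroup $\bar P$, then $\cP_x(\cdot,\nu)\circ J_{\bar P|P}(\nu)^{-1}$ is regular for imaginary $\nu$.
\item The Harish-Chandra Schwartz space $\mathcal{C}(X)$ is, as a topological $G$-module, a direct summand of a direct sum of modules $I_Q(\pi\otimes C^\infty(\Omega))$. Here $\pi$ is an irreducible unitary representation of a Levi subgroup $L$ of $Q$, and $\Omega$ is a compact torus of unramified characters of $L$. Only finitely many of these modules have nonzero vectors fixed by a given compact open subgroup.
\end{enumerate}
\end{thm}
Part (i) is the regularity of normalized Eisenstein integrals \cite[Proposition 8.5]{DHS21}. It applies because all $M^x$-invariant forms on a square-integrable $\tau$ are relatively square-integrable \cite{KT10}. Part (ii) is a weak form of the Paley--Wiener theorem \cite[\S1.1]{DHS21}. That theorem identifies $\mathcal{C}(X)$ with the invariants of a finite groupoid of scattering operators in a space of smooth sections of induced bundles, whose bases are finite quotients of such tori.

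Call $\nu\in\fa$ \emph{regular} if $\langle\alpha,\nu\rangle\neq0$ for all $\alpha\in\Sigma_\tau$.

\begin{prop}\label{split}
Let $\fq\subset\cA$ be the ideal of a linear subspace of $\fa$ which contains a regular vector. Then the periods $\cP_w$ induce an isomorphism of filtered modules
\[N_\fq\cong\bigoplus_{w:\ \fp_w\subset\fq}V_w\otimes(\cA/\fp_w)_\fq.\]
\end{prop}
\begin{proof}
We factor $\cP_x$ in the manner of \cite{LR03,MO22}. Let $Q=LV$ be the parabolic subgroup defined by $\xi+w\xi$ and put $P^c=(P\cap L)V$. The group $Q$ is $\theta_x$-stable. The roots of $L$ are those with $w\alpha=-\alpha$, so $\theta_x$ takes $P\cap L$ to its opposite in $L$. We have $P^x=M^xU^x$ and $(P^c)^x=M^xV^x$, with $U^x=U\cap V^x$. For each root $\alpha$ of $V$, at least one of $\alpha$ and $w\alpha$ occurs in $U$. Hence $V=(U\cap V)V^x$, and $U^x\backslash V^x\to(U\cap V)\backslash V$ is bijective. Integrating in stages in the domain of convergence, with suitable measures, we get
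\begin{equation}\label{factor}
\cP^P_x(\cdot,\nu)=\cP^{P^c}_x(\cdot,\nu)\circ J_{P^c|P}(\nu).
\end{equation}
Moreover $\cP_x^{P^c}$ is the intertwining period of $L$ for $P\cap L$, followed by integration over the compact space $Q^x\backslash G^x$.

Apply Theorem \ref{DHS}(i) to $L$. It shows that near $0$ the poles of $\cP_w$ lie on the hyperplanes $\langle\alpha,\nu\rangle=0$ with $\alpha\in\Sigma_\tau$ and $w\alpha\neq\alpha$. These linear forms are units in $\cA_\fq$. So $\cP_w$ defines a map $N_\fq\to V_w\otimes(\cA/\fp_w)_\fq$.

If $f$ is supported in $\{h_\xi\leq\langle\xi,w\xi\rangle\}$, then the integrals defining $\cP_w(f,\nu)$ have compact support. Thus $\cP_w$ vanishes on the steps of the filtration before $w$ and induces the identity on the graded piece of $w$. This proves the proposition.
\end{proof}

If $\tau$ is $M^x$-distinguished, then $\tau\circ\theta_x$ and $\tau^\vee$ should have the same parameter, and hence the same Plancherel factors. We prove directly what we need of this.

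\begin{lem}\label{symmetry}
If $V_w\neq0$, then $w\Sigma_\tau=\Sigma_\tau$.
\end{lem}
\begin{proof}
We use induction on $\dim H$. Choose $x$ belonging to $w$ with $\tau_{M^x}\neq0$. Let $\alpha$ be a reduced root with $w\alpha\neq\pm\alpha$. We must show that $\alpha\in\Sigma_\tau$ if and only if $w\alpha\in\Sigma_\tau$.

\emph{Step 1.} The connected centralizer of $\ker\alpha\cap\ker w\alpha\subset A_M$ is a $\theta_x$-stable reductive group with Levi subgroup $M$. Its roots are those in $\Lambda=\Z\alpha+\Z w\alpha$. It contains the Levi subgroups which define $\mu_\alpha$ and $\mu_{w\alpha}$. So we may replace $H$ by its $F$-form given by $\theta_x$, and assume that all roots lie in $\Lambda$.

Let $\gamma$ be a reduced root with $w\gamma\neq\pm\gamma$. If $\Z\gamma+\Z w\gamma=\Lambda$, then applying $1+w$ and $1-w$ shows that $\gamma\in\{\pm\alpha,\pm w\alpha\}$. Otherwise the group attached to $\gamma$ in the same way is smaller than $H$, and by induction $\gamma\in\Sigma_\tau$ if and only if $w\gamma\in\Sigma_\tau$.

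Choose a basis $\xi^+,\xi^-$ of the plane $\Lambda\otimes\mathbb{R}$ with $w\xi^\pm=\pm\xi^\pm$. For signs $a,b$, let $n_{ab}$ be the number of $\gamma\in\Sigma_\tau$ in the open quadrant
\[b\langle\gamma,\xi^-\rangle>0>a\langle\gamma,\xi^+\rangle.\]
Clearly $n_{ab}=n_{-a,-b}$. By the preceding paragraph, it remains to prove that the four numbers are equal, that is,
\begin{equation}\label{quadrant}
\sum_{a,b}ab\,n_{ab}=0.
\end{equation}
If $w$ fixes some $\gamma\in\Sigma_\tau$, then $-w$ acts on the plane as the reflection in $\gamma$, and the lemma is clear. So assume that $\fa^{-w}$ contains a regular vector.

\emph{Step 2.} Identify the modules $N$ for the various $P$ by the normalized operators. Let $k$ be the fraction field of $\cA/\fp_w$ and let $\cT$ be the largest submodule of finite length of $N_{\fp_w}$. By Proposition \ref{split}, each $\cP^P_w$ restricts to an isomorphism $j_P:\cT\to V_w\otimes k$. Fix bases, and let $o(P)$ be the order of $\det j_P$ along $\langle\xi^-,\nu\rangle=0$.

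For small $\epsilon>0$, let $P^o_{ab}$ and $P^c_{ab}$ be the parabolic subgroups defined by $b\xi^-+\epsilon a\xi^+$ and by $a\xi^++\epsilon b\xi^-$. Formula \eqref{factor} applies to this pair and gives
\begin{equation}\label{order}
o(P^c_{ab})-o(P^o_{ab})=n_{ab}\dim V_w.
\end{equation}

\emph{Step 3.} Let $L$ be the Levi subgroup whose roots are those orthogonal to $\xi^+$. Let $N^L$ be the sum of the modules $I^L(\tau\otimes\cA)_{L^y}$ over the $y\in X(L)$ with $\theta_y=w$ on $\fa_L$. Step 2 applies to it and gives isomorphisms $j^L_{P\cap L}:\cT^L\to V_w\otimes k$.

The groups $P^c_{a+}$ and $P^c_{a-}$ lie in the parabolic subgroup defined by $a\xi^+$, under which the orbits of these $y$ are closed. Restriction to these orbits gives a map $N\to N^L$. It commutes with the intertwining operators of $L$, and the periods $\cP_w$ for $P^c_{a\pm}$ are its composites with those of $L$. So it maps $\cT$ isomorphically onto $\cT^L$, and $o(P^c_{a+})-o(P^c_{a-})$ can be computed in $L$. Since $P^c_{ab}\cap L$ does not depend on $a$, neither does this difference. Thus $\sum ab\,o(P^c_{ab})=0$.

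Now let $L$ be the Levi subgroup whose roots are those orthogonal to $\xi^-$. The groups $P^o_{+b}$ and $P^o_{-b}$ lie in the parabolic subgroup defined by $b\xi^-$, under which the corresponding orbits are open. Extension by zero gives a map $N^L\to N$, again compatible with the intertwining operators of $L$ and with $\cP_w$. In the same way, $o(P^o_{+b})-o(P^o_{-b})$ does not depend on $b$. Thus $\sum ab\,o(P^o_{ab})=0$.

Since $V_w\neq0$, these two relations and \eqref{order} give \eqref{quadrant}.
\end{proof}

\section{The multiplicity formula for standard modules}
This section proves Theorem \ref{main}. The main point is that $N$ descends to the ring of invariants $\cB=\cA^{W_\tau^0}$, where it has a simple structure. The ring $\cB$ is a power series ring, and $\cA$ is free over it of rank $|W^0_\tau|$. Let $\fn$ be the maximal ideal of $\cB$.

The normalized operators define a semilinear action of $W_\tau$ on $I_\cA$, up to a constant cocycle. By the Knapp--Stein theorem \cite{Sil78}, \cite[\S2]{Art93}, the elements of $W_\tau^0$ act on $I_\cA/\fm I_\cA=I_P(\tau)$ by scalars and those of $R_\tau$ act by linearly independent operators. We scale the former to be the identity modulo $\fm$. This gives a true action of $W^0_\tau$, normalized by $\tilde R_\tau$. Let $I_\cB$ be its module of invariants.

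The vectors of $I_\cA$ fixed by a small compact open subgroup form a finite free $\cA$-module. The average of a basis over $W_\tau^0$ is again a basis. Therefore
\begin{equation}\label{descent}
I_\cA=I_\cB\otimes_\cB\cA,\qquad N=\cM\otimes_\cB\cA,\qquad\mbox{where }\cM=(I_\cB)_{H(F)}.
\end{equation}
The $\cB$-module $\cM$ is finitely generated, by Proposition \ref{filtration}. Put $I_n=I_\cB/\fn^nI_\cB$. It is a successive extension of $\dim\cB/\fn^n$ copies of $I_P(\tau)$, so it is tempered.

\begin{lem}\label{frobenius}
Let $D$ be an $\cA$-module of finite length killed by $\fn^n$. Then
\[\Hom_G(I_n,I_P(\tau\otimes D))\cong\bigoplus_{r\in R_\tau}D,\]
naturally in $D$ and $n$, where $\cB$ acts on the summand indexed by $r$ through the automorphism $r$.
\end{lem}
\begin{proof}
The image of $A_M$ generates $\cA$ topologically. So by Schur's lemma, the $M$-submodules of $\tau\otimes D$ come from $\cA$-submodules of $D$, and the $M$-maps between such representations come from $\cA$-linear maps.

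Lift each $r\in R_\tau$ to $\tilde R_\tau$. The maps $f\mapsto(rf)(1)$ give an $M$-map
\[e:r_P(I_n)\longrightarrow\bigoplus_{r\in R_\tau}\tau\otimes\cA/\fn^n\cA.\]
It is surjective modulo $\fm$, because the operators $r$ on $I_P(\tau)$ are linearly independent. Hence it is surjective. By \cite[III.3]{Wal03}, $\tau$ occurs $|W_\tau|$ times in $r_P(I_P(\tau))$. So it occurs $|W_\tau|\dim\cB/\fn^n$ times in both the source and the target of $e$, and does not occur in the kernel. Thus every $M$-map $r_P(I_n)\to\tau\otimes D$ factors through $e$. Now use Frobenius reciprocity.
\end{proof}

\begin{lem}\label{summand}
The $\cB$-module $\cM$ is a direct summand of a finite sum of modules $\cA/\fq$, where each $\fq$ is the ideal of a linear subspace of $\fa$.
\end{lem}
\begin{proof}
The Matlis dual of $\cM$ is
\[\varinjlim_n\Hom_{H(F)}(I_n,\C)=\varinjlim_n\Hom_G(I_n,C^\infty(X)).\]
On each cone of the relative Cartan decomposition of $X$, a generalized matrix coefficient is an ordinary matrix coefficient \cite{Lag08}. On such a cone, the volumes of the orbits of a compact open subgroup $K$ grow like the modulus character \cite{KT10}. As $I_n$ is tempered, its generalized matrix coefficients are therefore bounded by $\mathrm{vol}(K\cdot x)^{-1/2}$ times a power of a logarithmic norm. So we may replace $C^\infty(X)$ by the smooth continuous dual of $\mathcal{C}(X)$.

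By Theorem \ref{DHS}(ii), the Matlis dual of $\cM$ is then a direct summand of a finite sum of modules
\[\varinjlim_n\Hom_G(I_n,I_Q(\pi\otimes\mathcal{D}(\Omega))),\]
where $\pi$ is irreducible and unitary and $\mathcal{D}(\Omega)$ is the space of distributions on $\Omega$. An $L$-map $r_Q(I_n)\to\pi\otimes\mathcal{D}(\Omega)$ has $A_L$-finite image. So it takes values in distributions with finite support, and the possible points of the support do not depend on $n$. After twisting $\pi$, we may replace $\mathcal{D}(\Omega)$ by the space $\mathcal{D}_1$ of distributions supported at the identity.

Suppose that there is a nonzero map. Then $\pi$ is a subquotient of $r_Q(I_n)$ with unitary central character, so it is tempered \cite[III.3]{Wal03}. Hence $\pi$ is a summand of a representation induced from a square-integrable pair $(M_1,\tau_1)$. The representation of $G$ induced from this pair has a constituent in common with $I_P(\tau)$, so the pair is conjugate to $(M,\tau)$ by \cite[III.4]{Wal03}. Using conjugation and the normalized operators, we see that $I_Q(\pi\otimes\mathcal{D}_1)$ is a summand of $I_P(\tau\otimes D)$. Here $D$ is the Matlis dual of $\cA/\fq$, and $\fq$ is the ideal of the subspace of $\fa$ corresponding to the Lie algebra of $\Omega$. By Lemma \ref{frobenius}, the module $\varinjlim\Hom_G(I_n,I_P(\tau\otimes D))$ is the Matlis dual of $\bigoplus_{r}\cA/r\fq$. This proves the lemma.
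\end{proof}

We also need a fact from invariant theory, which goes back to Springer \cite{Spr74}.

\begin{lem}\label{springer}
Let $W$ be a finite reflection group on $\fa$, normalized by an involution $\vartheta$ which preserves a chamber. Then the image of $\C[\fa_\C]^W$ in $\C[\fa_\C^\vartheta]$ is a polynomial ring.
\end{lem}
\begin{proof}
Choose basic invariants which are eigenvectors of $\vartheta$. Then the fixed locus of $\vartheta$ in $\fa_\C/W$ is an affine space. The map from $\fa_\C^\vartheta$ to this locus is finite, and it is \'etale at a $\vartheta$-fixed point of the open chamber. So it is surjective.
\end{proof}

\begin{prop}\label{structure}
The module $\cM$ is a direct sum of modules $\cB/(\fp_w\cap\cB)$, for involutions $w$ with $w\rho_\tau=-\rho_\tau$.
\end{prop}
\begin{proof}
Let $\cM'$ be an indecomposable summand of $\cM$. By Lemma \ref{summand} and the Krull--Schmidt theorem over the complete local ring $\cB$, it is a summand of some $\cA/\fq$. Put $\fr=\fq\cap\cB$. Then $\cB/\fr$ embeds in $\cM$, and so $\cA/\fr\cA$ embeds in $N$ by \eqref{descent}. Hence every $W^0_\tau$-conjugate of $\fq$ is an associated prime of $N$. By Proposition \ref{filtration}, each of them has the form $\fp_w$ with $V_w\neq0$.

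Write $\fq=\fp_w$. After localizing at $\fq$, the graded pieces of $N$ other than that of $w$ have no nonzero submodule of finite length. So every submodule of finite length of $N_\fq$ is killed by $\fq$. This applies to $\cA_\fq/\fr\cA_\fq$. Thus $\cB\to\cA$ is unramified at $\fq$, which means that $\fa^{-w}$ lies in no wall of $\Sigma_\tau$.

Replacing $\fq$ by a $W_\tau^0$-conjugate, we may assume that $\fa^{-w}$ meets the open positive chamber of $\Sigma_\tau$. By Lemma \ref{symmetry}, the involution $-w$ preserves $\Sigma_\tau$. So it preserves that chamber and fixes $\rho_\tau$. By Lemma \ref{springer}, the ring $\cB/\fr$ is regular. Its finite extension $\cA/\fq$ is also regular, hence free over it. Therefore $\cM'\cong\cB/\fr$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (i) is the case $r=1$ of part (ii). By Lemma \ref{unitary} we may assume that $\tau$ is unitary. The regular vector $\rho_\tau$ lies in $\fa_L$. So we can change $P$, without changing the positive roots of $\Sigma_\tau$, so that it lies in a parabolic subgroup $Q$ with Levi subgroup $L$. Then the action of $r$ on $I_\cA=I_Q(I^L(\tau\otimes\cA))$ is induced from $L$.

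Let $\fs\subset\cA$ be the ideal of $\mathbb{R}\rho_\tau$ and let $k$ be the fraction field of $\cA/\fs$. By Proposition \ref{structure}, the module $N/\fs N=\cM\otimes_\cB\cA/\fs$ is free over $\cA/\fs$. The element $r$ acts on it linearly and with finite order, so its trace is a constant. Consequently
\begin{equation}\label{constant}
m_H(\Theta^G_{\tau,r})=\tr(r\mid N/\fm N)=\tr(r\mid N\otimes_\cA k).
\end{equation}

Choose $\eta\in\fa_L$ in general position in the chamber of $Q$, and choose $\xi$ close to $\eta$. The $Q$-stable open sets $\{h_\eta\leq c\}$ define an $r$-stable filtration of $N$, which is refined by that of Proposition \ref{filtration}. By Proposition \ref{split}, it splits after localizing at $\fs$. So the trace \eqref{constant} is a sum over the level sets of $h_\eta$. As in \S2, these are of two kinds.
\begin{itemize}
\item The level set consists of the $Q$-orbits of those $x\in X(L)$ which induce a given involution of $\fa_L$. The contribution of $x$ to $N\otimes k$ is $(I^L(\tau)\otimes k)_{L^x}$, where $L$ acts on $k$ by the universal character of the line $\C\rho_\tau$. If $\theta_x\rho_\tau\neq-\rho_\tau$, then the action of $A_L^x$ shows that this is zero. Otherwise it is $I^L(\tau)_{L^x}\otimes k$, and $r$ has trace $m_{L_x}(\Theta^L_{\tau,r})$ on it.
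\item No involution $w$ occurring in the level set preserves $\fa_L=\fa^r$. Then none of them commutes with $r$. The corresponding subquotient $C$ of $N_\fs$ is a direct sum of modules $(\cA/\fp_w)_\fs$. Its filtration by dimension of support is split and $r$-stable. Each graded piece is the direct sum of its $\fp_w$-torsion submodules, and $r$ permutes these without fixed points. So $r$ has trace $0$ on $C\otimes k$.
\end{itemize}
Adding up the contributions gives the formula in (ii).
\end{proof}

\begin{rem}
Let $H=\Uu_n$ and let $\pi=\tau_1\times\cdots\times\tau_t$ be generic and Galois invariant, with each $\tau_i$ essentially square-integrable. Given the square-integrable case \cite{FLO12}, exactly one involution $w$ contributes to Theorem \ref{main}(i). The sum of the multiplicities over the two Hermitian forms is then $2^k$, where $k$ is the number of $i$ with $\tau_i^\sigma\cong\tau_i$. This recovers the multiplicity theorem of \cite{BP20}.
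\end{rem}

\begin{rem}
Let $H=\Sp_4$ and $\tau=\chi_1\otimes\chi_2$, where the $\chi_i$ are nontrivial quadratic characters of $E^\times/F^\times$. If $\chi_1=\chi_2$, then Theorem \ref{main}(i) gives $4+2=6$, in agreement with \cite[\S4, (d2)]{Lu19}. If $\chi_1\neq\chi_2$, then it gives $4+2+2+1=9$, whereas \cite[\S4, (d1)]{Lu19} lists $8$. Writing $\chi_i=\eta_i\circ N_{E/F}$, the ninth lift is $\eta_1\oplus\eta_1\omega_{E/F}\oplus\eta_2\oplus\eta_2\omega_{E/F}\oplus\C$.
\end{rem}

\section{The Prasad conjecture for non-elliptic parameters}
In this section $H$ is quasi-split, and we fix Galois-stable pinnings of $H$ and $\hat H$. Let $\rho$ and $\rho^\vee$ be half the sums of the positive absolute roots and coroots of $H$, and let $w_0$ be the longest element of the Weyl group $W$. Fix $\ell\in W_F\setminus W_E$. In ${}^LH^{op}=\hat H\rtimes W_F$, the group $W_E$ acts as it does for $H$, and $\ell$ acts by the pinned automorphism $\ell^{op}=-w_0\ell$.

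\subsection{The Galois side}
The character $\chi_H$ need not restrict to $\chi_{L_x}$, so we allow a twist, as in \cite{BP18}. For $z\in Z(\hat H)^{W_F}$ with $z^2=1$, let $\chi_z$ be the character of $H(F)$, and of its inner forms, attached to the cocycle of $W_F$ which is trivial on $W_E$ and sends $\ell$ to $z$. Prasad's character is $\chi_H=\chi_{z_H}$, where $z_H=(2\rho)(-1)$. A \emph{$z$-extension} of a parameter $\phi$ of $G$ is an element $y\in\hat H\rtimes\ell\subset{}^LH^{op}$ such that
\[y\phi(u)y^{-1}=\phi(\ell u\ell^{-1})\quad(u\in WD_E),\qquad y^2=z\,\phi(\ell^2).\]
For $z=1$, these are the values $\tphi(\ell)$ of the lifts of $\phi$.

Choose $P=MU$ so that $\phi$ comes from a discrete parameter $\phi_M$ of $M$ with dominant exponent. Then $T_\phi=(Z(\hat M)^{W_E})^\circ$ is a maximal torus of $Z^\circ_\phi$, with Lie algebra $\fa_\C$, and $B_\phi=Z_\phi^\circ\cap\hat P$ is a Borel subgroup. Since $Z(\hat M)^{W_E}=T_\phi Z(\hat H)^{W_E}$, the representations $\lambda$ relevant to $G$ are those of
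\[\bar S_\phi=Z_\phi/Z_\phi^\circ Z(\hat H)^{W_E}=N_{Z_\phi}(B_\phi,T_\phi)/Z(\hat M)^{W_E}.\]
Let $Y_{\phi,z}$ be the set of $z$-extensions which normalize $(B_\phi,T_\phi)$, modulo conjugation by $Z(\hat M)^{W_E}$. It is a finite $\bar S_\phi$-set.

\begin{lem}\label{degree}
The right hand side of \eqref{refined} is the multiplicity of $\lambda$ in the permutation representation on $Y_{\phi,1}$.
\end{lem}
\begin{proof}
Let $C\subset\fz_\phi$ be the $Z_\phi^\circ$-orbit of half the sum of the positive coroots of $Z^\circ_\phi$. It is stable under all automorphisms of $Z_\phi^\circ$, and its points correspond to the Borel pairs of $Z_\phi^\circ$.

An extension $y=\tphi(\ell)$ acts on $Z^\circ_\phi$ as an involution. By \cite{Ste68} it preserves a Borel pair, which we may take to be $(B_\phi,T_\phi)$, and then $\fa_\C^y$ is a Cartan subalgebra of $\fz_{\tphi}$. By Chevalley's theorem and Lemma \ref{springer}, the variety $\fz_{\tphi}/\!/Z_{\tphi}^\circ$ is finite and flat over its image in $\fz_\phi/\!/Z_\phi^\circ$. The curve $t\mapsto tC$ in this image is fixed pointwise by the finite group $S_{\tphi}$. So $D_{\tphi}$ is isomorphic, as a representation of $S_{\tphi}$, to the coordinate ring of the fiber over $C$. As $C$ is regular, that fiber is reduced. Its points are the $Z_{\tphi}^\circ$-orbits in $C^y$.

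By Frobenius reciprocity, the sum over $\tphi$ is therefore the multiplicity of $\lambda$ in the permutation representation on the $Z_\phi^\circ Z(\hat H)^{W_E}$-orbits of pairs $(y,c)$ with $c\in C^y$. This set of orbits is $Y_{\phi,1}$.
\end{proof}

For $s\in\bar S_\phi$, put $\Theta_{\phi,s}=\sum_\lambda\tr\lambda(s)\,\pi(\phi,\lambda)$. The Prasad conjecture for the character $\omega=\chi_H\chi_z$ is the family of identities
\begin{equation}\label{fixed}
\sum_{\alpha\in H^1(\Gal(E/F),G)}m_{H_\alpha}(\Theta_{\phi,s})=|Y_{\phi,z}^s|,\qquad s\in\bar S_\phi.
\end{equation}
By Lemma \ref{degree}, for $z=1$ this family is equivalent to \eqref{refined} for all $\lambda$.

An element $s$ acts on $\fa$ through some $r\in N_G(M)/M$, and these $r$ form the $R$-group of $\phi$. Let $L\supset M$ be the Levi subgroup with $\fa_L=\fa^r$. Then $s$ lies in $\bar S_{\phi_L}\subset\bar S_\phi$, where $\phi_L$ is $\phi_M$ viewed as a parameter of $L$. The parameter $\phi$ is called \emph{elliptic} if $L=G$ for some $s$. Thus $\phi_L$ is always elliptic. We use the following properties, which belong to Arthur's conjectural description of $R$-groups \cite[\S7]{Art89}.
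\begin{itemize}
\item[(A1)] For each $\tau$ in the packet of $\phi_M$, the walls of $\Sigma_\tau$ in $\fa$ are the root hyperplanes of $Z^\circ_\phi$.
\item[(A2)] There are constants $c_\tau$ such that $\Theta_{\phi,s}=\sum_\tau c_\tau\Theta^G_{\tau,r}$ and $\Theta_{\phi_L,s}=\sum_\tau c_\tau\Theta^L_{\tau,r}$. Here $\tau$ runs over the members of the packet of $\phi_M$ fixed by $r$, and $r$ is lifted to each $\tilde R_\tau$.
\end{itemize}

\subsection{Reduction to elliptic parameters}
\begin{proof}[Proof of Theorem \ref{reduction}]
Fix $s$, and let $r$ and $L$ be as above. We show that \eqref{fixed} for $(\phi,s)$ follows from \eqref{fixed} for $(\phi_L,s)$ and certain quasi-split forms of $L$. This gives (i). It also gives (ii), since $L=M$ whenever $r=1$, and in particular for $s=1$.

By (A1), the vector $\rho_\tau\in\fa_L$ does not depend on $\tau$ and is regular for $Z_\phi^\circ$. Hence $Z_{\phi_L}^\circ=T_\phi$. We may assume that $L$ is the Levi subgroup of a standard parabolic subgroup $Q\supset P$. Write $\rho=\rho_L+\rho_Q$ with $\rho_Q\in\fa_L$. Let $\mathcal{W}$ be the set of $v\in W^{W_E}$ such that
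\begin{itemize}
\item $v\ell$ permutes the simple absolute roots of $L$;
\item $v\,\ell(v)=1$;
\item $v\ell(\rho_\tau)=-\rho_\tau$.
\end{itemize}
We will write both sides of \eqref{fixed} as sums over $\mathcal{W}$. We use the Tits lifts $n_v$ \cite[\S9.3]{Spr98}, in $H$ and in $\hat H$. They commute with pinned automorphisms. If $v$ takes a simple root to a simple root, then $n_v$ matches the corresponding vectors of the pinning. Finally $n_vn_{v^{-1}}$ equals $(\rho^\vee-v\rho^\vee)(-1)$ in $H$ and $(\rho-v\rho)(-1)$ in $\hat H$.

\emph{The automorphic side.} By (A2) and Theorem \ref{main}(ii), applied to each $H_\alpha$, the left hand side of \eqref{fixed} is $\sum_xm_{L_x}(\Theta_{\phi_L,s})$. The sum is over the $L$-orbits of $x\in G$ with $x\sigma(x)=1$, $\theta_xL=L$ and $\theta_x\rho_\tau=-\rho_\tau$. Each such $x$ lies in $Ln_v$ for a unique $v\in\mathcal{W}$.

Conversely, let $v\in\mathcal{W}$ and write $E=F(\sqrt d)$. The cocharacter $\gamma=\rho^\vee-v\rho^\vee$ takes values in $A_L$ and satisfies $v\ell(\gamma)=-\gamma$. So $x_v=\gamma(\sqrt d)n_v$ satisfies
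\[x_v\sigma(x_v)=\gamma(\sqrt d)\,\gamma(-\sqrt d)^{-1}\,\gamma(-1)=1.\]
The involution $\theta_{x_v}$ preserves the pinning of $L$. It defines a quasi-split form $L_v$, on whose root datum $\ell$ acts by $v\ell$. The $L$-orbits of cocycles in $Ln_v$ form the set $H^1(\Gal(E/F),L_v(E))$. The character $\chi_H\chi_z$ restricts to the character given by the same cocycle in $Z(\hat L)$. This is $\chi_{L_v}\chi_{z'}$, where $z'=zz_Hz_L$. So the left hand side of \eqref{fixed} is the sum over $v\in\mathcal{W}$ of the left hand sides for $(L_v,z',\phi_L,s)$.

\emph{The Galois side.} Let $y$ represent a point of $Y_{\phi,z}$ fixed by $s$. Its action on $\fa$ commutes with $r$, so it preserves $\fa_L$. It also fixes $\rho_\tau$, by (A1). Therefore $y$ normalizes $\hat L$ and $\hat L\rtimes W_E$, and $y^2\in\hat L\rtimes W_E$. It follows that $y\in\hat Ln_u\rtimes\ell$ for a unique $u\in W^{W_E}$ such that $u\ell^{op}$ permutes the simple roots of $L$. Moreover $u\,\ell^{op}(u)=1$ and $u\ell^{op}$ fixes $\rho_\tau$. These conditions say precisely that
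\[u\ell^{op}=-w_0^Lv\ell,\qquad\mbox{that is,}\qquad u=w_0^Lvw_0,\]
for some $v\in\mathcal{W}$. Conversely, a $z$-extension in such a coset normalizes $Z_{\phi_L}^\circ=T_\phi$ and fixes $\rho_\tau$, so it normalizes $B_\phi$.

Fix $v\in\mathcal{W}$ and write $w=v\ell$. Then $\beta=\rho-v\rho=\rho_Q-w\rho_Q$ is a cocharacter of $Z(\hat L)^{W_E}$ fixed by $u\ell^{op}$, and $\rho-u\rho=\rho_Q+w\rho_Q$. Put $y_v=\beta(\sqrt{-1})n_u\rtimes\ell$. Then
\[y_v^2=(\beta+\rho-u\rho)(-1)\rtimes\ell^2=(2\rho_Q)(-1)\rtimes\ell^2=z_Hz_L\rtimes\ell^2.\]
The element $y_v$ acts on $\hat L\rtimes W_E$ exactly as $\ell$ does in ${}^LL_v^{op}$. Hence $my_v\mapsto m\rtimes\ell$ is a $Z_{\phi_L}$-equivariant bijection from the $z$-extensions of $\phi$ in $\hat Ly_v$ to the $z'$-extensions of $\phi_L$ for $L_v$. On both sides we take classes modulo $Z(\hat M)^{W_E}$. So the right hand side of \eqref{fixed} is the sum over $v\in\mathcal{W}$ of the right hand sides for $(L_v,z',\phi_L,s)$. This proves the theorem.
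\end{proof}

\subsection{The Prasad conjecture for principal series}
\begin{proof}[Proof of Corollary \ref{ps}]
By Lemma \ref{degree}, the right hand side is $|Y_{\phi,1}|$. For principal series, (A1) follows from the rank one Plancherel measures \cite{Key87}. Apply the preceding proof with $s=1$ and $L=M=T(E)$, using Theorem \ref{main}(i) for $I_B(\chi)$ in place of (A2). It remains to check \eqref{fixed} for an $F$-torus $S$, a character $\chi$ of $S(E)$ and any $z$. (For $z=1$, see \cite[\S14]{Pra15}.)

The left hand side is $|H^1(\Gal(E/F),S(E))|$ if $\chi|_{S(F)}=\chi_z$, and $0$ otherwise. Consider the exact sequence
\[1\longrightarrow\hat S^{op}\longrightarrow\mathrm{Ind}_{W_E}^{W_F}\hat S\longrightarrow\hat S\longrightarrow1.\]
On $H^1(W_F,-)$, the second map induces the restriction of characters from $S(E)$ to $S(F)$. A $z$-extension of $\phi$ gives a cocycle of $W_F$ in the middle term which represents $\chi$ and maps exactly to the cocycle defining $\chi_z$, and conversely. Since the second map is surjective, such a cocycle exists if and only if $\chi|_{S(F)}=\chi_z$.

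In that case $Y_{\phi,z}$ is a torsor under the kernel of $H^1(W_F,\hat S^{op})\to H^1(W_E,\hat S)$. By the Langlands correspondence for tori, this kernel is dual to the cokernel of the norm map $S(E)\to S^{op}(F)$, which is
\[\{t\in S(E):t\sigma(t)=1\}\big/\{t\sigma(t)^{-1}:t\in S(E)\}=H^1(\Gal(E/F),S(E)).\]
So the two sides of \eqref{fixed} agree.
\end{proof}

\end{document}
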